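# Finite-time bubbling of the harmonic map flow and the Teichmüller harmonic map flow into general targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be any closed real analytic Riemannian manifold with $\pi_2(N)\neq0$. We prove that every homotopy class of maps from any closed surface into $N$ contains a smooth map whose harmonic map flow blows up in finite time, and that the same is true for the Teichmüller harmonic map flow. No symmetry or nondegeneracy is assumed. For smooth targets that are not aspherical we obtain blow-up unless the target is covered by minimal spheres.

## 1 Introduction

Let $M$ be a closed surface and $N$ a closed connected Riemannian manifold. We consider the gradient flow

$$\partial_tu=\tau_g(u),\qquad \partial_tg=\tfrac{\eta^2}{4}\,\mathrm{Re}\big(P_g\Phi(u,g)\big)\tag{1.1}$$

of the energy $E(u,g)=\frac12\int_M|du|_g^2\,dv_g$. Here $\tau_g$ is the tension field, $\Phi$ is the Hopf differential and $P_g$ projects onto holomorphic quadratic differentials. For $\eta=0$ the metric $g$ is fixed and arbitrary, and (1.1) is the harmonic map flow of Eells and Sampson [12]. For $\eta>0$ the surface is oriented, $g$ has constant curvature, and (1.1) is the Teichmüller harmonic map flow of Rupflin and Topping [23], see also [8].

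Both flows have global weak solutions, by work of Struwe [29], Rupflin [21] and Rupflin–Topping [25]. These solutions pass through singular times at which harmonic spheres bubble off. If $N$ contains no nonconstant harmonic sphere, then all solutions are smooth for all time [29, 24]. By Sacks and Uhlenbeck [27], such a target is aspherical.

This paper concerns the converse question: for which targets do finite-time singularities actually occur? The examples known to us all rely on a special target. Chang, Ding and Ye [4] found the first one, for symmetric maps into the round $S^2$. Raphaël and Schweyer [19] described corotational blow-up into surfaces of revolution, and Dávila, del Pino and Wei [7] removed the symmetry of the map for the round $S^2$. Topping [32] obtained singularities in certain warped products, and Chen and Li [5] in connected sums of three-manifolds. For wave maps, the analogous question was recently answered by Colbrook [6] for targets of dimension at most three and for generic metrics.

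### 1.1 Existence of singularities

We call a map $S^2\to N$ *essential* if it is not null-homotopic. If $\pi_2(N)\ne0$, then the infimum $E_*>0$ of the energy of essential maps is attained [27]. We call the maps that attain it *minimising spheres*. Our main result is the following.

**Theorem 1.1.** *Let $N$ be a closed real analytic Riemannian manifold with $\pi_2(N)\neq0$. Fix any $M$, $\eta\geq0$ and initial metric $g_0$ as above, a smooth map $\bar u:M\to N$, a nonempty open set $U\subset M$ and a time $T_0>0$. Then there is a smooth map $u_0$, homotopic to $\bar u$ and equal to $\bar u$ outside $U$, such that the solution of (1.1) starting at $(u_0,g_0)$ becomes singular before time $T_0$. At the first singular time the metric remains regular and exactly one bubble forms. This bubble is a minimising sphere.*

Thus $\pi_2(N)=0$ is a necessary condition for the global regularity of either flow into an analytic target. The minimising spheres in the theorem may be branched, may have non-integrable Jacobi fields and may form a singular moduli space.

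The proof divides according to whether the minimising spheres cover $N$. If they do not, then analyticity is not needed, and higher homotopy groups can be used as well. Suppose that $\pi_k(N)\ne0$ for some $k\geq2$. A *sweepout* based at $q\in N$ is a continuous family of smooth maps $S^2=\mathbb R^2\cup\{\infty\}\to N$, parametrised by $[0,1]^{k-2}$, that represents a nonzero element of $\pi_k(N,q)$. We ask that the maps equal $q$ outside the unit disc and are constant for boundary parameters. Let $E_k>0$ be the infimum over sweepouts of the maximal energy [27]. A path in $N$ can be traversed on a long annulus with arbitrarily small energy, so $E_k$ does not depend on $q$, and $E_2=E_*$.

**Theorem 1.2.** *Let $N$ be a smooth closed Riemannian manifold with $\pi_k(N)\neq0$ for some $k\ge2$. Suppose that some point $q\in N$ lies on no nonconstant harmonic sphere of energy at most $E_k$. If $k=2$, it suffices that $q$ lies on no minimising sphere. Then the conclusion of Theorem 1.1 holds, apart from the description of the bubble.*

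Theorem 1.2 is the easier result. As in [32, 5], the singularity is forced by a neck that the flow cannot sustain, in view of the no-neck theorem of Qing and Tian [18].

**Remark 1.3.** The proof of Theorem 1.1 also applies to a smooth target whose minimising spheres are immersed and form a manifold whose tangent spaces consist of all Jacobi fields. In that case $f\equiv0$ in Section 2, and Lemmas 2.2 and 2.3 follow from Sard's theorem. This includes every smooth metric on $S^2$ and every Kähler metric on $\mathbb{CP}^n$. We do not settle the remaining cases, in which $N$ is covered by minimal spheres and is either merely smooth or has $\pi_2(N)=0$, nor the case of aspherical targets that contain harmonic spheres.

### 1.2 A frequency function for maps that carry a bubble

If the minimising spheres cover $N$, then a bubble can attach itself anywhere and no neck is available. We instead make the bubble shrink through its interaction with the first derivative of the surrounding map. This mechanism is unstable already for the round $S^2$, because the bubble can rotate and expand again [3]. In a general target the bubble can also change its shape, or move a branch point to the point of attachment, and so switch off the interaction.

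We therefore do not construct an approximate solution. We work in self-similar variables with time $s=-\log(T-t)$, and let $Q$ be Struwe's Gaussian weighted energy [30] minus $E_*$. We divide $Q$ by a quantity $H$ which is the weighted $L^2$ norm squared away from the bubble, and the moment of inertia of the energy near it. The quotient $Q/H$ is almost monotone. It equals $\frac14$ for an infinitesimal bubble on a linear map, and it is about $\frac14+\frac1{2s}$ for a bubble that collapses at time $T$ at the rate predicted in [2]. The main estimate shows that the intermediate level $\frac14+\frac1{10s}$ can only be crossed downwards. A degree argument over the moduli space of minimising spheres then shows that not every solution can cross it while remaining smooth.

The quotient is modelled on Poon's parabolic frequency [17], and on the use of frequency functions at singular points of the Stefan problem by Figalli, Ros-Oton and Serra [13]. Łojasiewicz inequalities near a single bubble were developed by Rupflin [22], and with a Gaussian weight by Rupflin, Waldron and Woodward [26]. We need a stronger, superquadratic estimate for the internal energy of the bubble, which holds near a suitably chosen point of $N$. The final step is a Ważewski-type argument, as used in blow-up problems by Merle and Zaag [16].

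In Section 2 we study the minimising spheres. Section 3 contains the estimates at a fixed time. In Section 4 we apply them to the flow and prove both theorems.

## 2 Analysis of the minimising spheres

In this section and the next, $N$ is analytic and $\pi_2(N)\ne0$. We embed $N$ isometrically and analytically in $\mathbb R^K$. We write $\pi_N$ for the nearest point projection, $P_q$ for the projection onto $T_qN$, and $A_q$ for the second fundamental form, precomposed with $P_q$. Then

$$(1-P_q)(q'-q)=\tfrac12A_q(q'-q,q'-q)+O(|q'-q|^3)\qquad\text{for }q,q'\in N.\tag{2.1}$$

The tension $\tau(w)=\Delta w-A_w(\nabla w,\nabla w)$ of an $H^1$ map acts on $Y\in H^1\cap L^\infty$ by the conformally invariant pairing

$$(\tau(w),Y)=-\int\nabla w\cdot\nabla Y+A_w(\nabla w,\nabla w)\cdot Y.\tag{2.2}$$

A nonconstant map $w\in H^1(S^2,N)$ is *balanced* if its energy measure on $S^2\subset\mathbb R^3$ has centre of mass zero. For each nonconstant $w$ there are a unique *centre* $\xi\in\mathbb R^2$ and *scale* $\lambda>0$ such that $w^\flat(z):=w(\xi+\lambda z)$ is balanced, and these depend continuously on $w$ [10].

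Let $\mathcal M$ be the set of balanced minimising spheres. It is compact in $C^\infty$, and every sequence of balanced essential maps with energy tending to $E_*$ subconverges to an element of $\mathcal M$ strongly in $H^1$. Indeed, an essential sphere that splits off from such a sequence carries energy at least $E_*$ [27, 11], whereas balancing allows at most $E_*/2$ to concentrate at a point. So the weak limit is essential and no energy is lost.

We first record a form of the Lyapunov–Schmidt reduction, cf. [28].

**Lemma 2.1.** *There are finitely many families $(\omega_\kappa)_{\kappa\in V}$ in $C^4(S^2,N)$, each analytic in a neighbourhood of a closed Euclidean ball $V$, such that $f(\kappa):=E(\omega_\kappa)-E_*$ satisfies*

$$f\geq0,\qquad\|\tau(\omega_\kappa)\|_{C^1}\le C|df|\le Cf^{1/2},$$

*and such that the following holds for small $\mu$. If $w$ is balanced and essential with $E(w)\le E_*+\mu^2$, then for some interior point $\kappa$ of one of the balls, $\zeta:=w-\omega_\kappa$ has these properties.*

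*(a) $f(\kappa)+\|\zeta\|_{H^1}^2\le C\mu^2$.*

*(b) Set $\mathcal B(\phi)=\int|\nabla\phi|^2-A_{\omega_\kappa}(\nabla\omega_\kappa,\nabla\omega_\kappa)\cdot A_{\omega_\kappa}(\phi,\phi)$. For all $\phi\in H^1(S^2,\mathbb R^K)$,*

$$c\|\phi\|_{H^1}^2\le\mathcal B(\phi)+C\|\phi-\zeta\|_{L^2}^2+C\mu^4.$$

*(c) Let $Y=\partial_\kappa\omega_\kappa[\dot\kappa]$ with $\dot\kappa$ bounded, or let $Y$ be the derivative of $\omega_\kappa$ along a bounded conformal vector field. Then*

$$|(\tau(w)-\tau(\omega_\kappa),Y)|\le C\int_{S^2}\big(|\nabla\zeta|^2|Y|+|\zeta|^2\big)+Cf(\kappa).$$

*Here $(\tau(\omega_\kappa),Y)$ equals $-df[\dot\kappa]$ in the first case and $0$ in the second.*

*Proof.* Fix $\omega_0\in\mathcal M$. Let $\mathcal J$ be its space of Jacobi fields and $\Pi$ the $L^2$ projection onto $\mathcal J$. For small $\kappa\in\mathcal J$, the analytic implicit function theorem gives $\omega_\kappa$ and $k\in\mathcal J$ with

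$$\Pi(\omega_\kappa-\omega_0)=\kappa,\qquad\tau(\omega_\kappa)=-P_{\omega_\kappa}k.$$

This family contains all harmonic maps near $\omega_0$, and $k=\nabla f(\kappa)$. As $f\geq0$ is smooth, $|df|^2\le Cf$.

Write $\phi^\top$ and $\phi^\perp$ for the tangential and normal parts along $\omega_\kappa$. The form $\mathcal B$ is a compact perturbation of the Dirichlet integral. At $\kappa=0$ its restriction to tangent fields is the second variation, which is nonnegative with kernel $\mathcal J$. Rellich's theorem therefore gives

$$c\|\phi\|^2_{H^1}\le\mathcal B(\phi)+C|\Pi\phi|^2+C\|\phi^\perp\|_{L^2}^2\tag{2.3}$$

at $\kappa=0$, and hence for small $\kappa$.

By compactness, finitely many $\omega_0$ suffice to make each $w$ as close in $H^1$ to one of them as we require. Put $\kappa=\Pi(w-\omega_0)$. Then $\Pi\zeta=0$, and (2.1) gives $\|\zeta^\perp\|_{L^2}\le C\|\zeta\|_{H^1}^2$ and

$$E(w)-E(\omega_\kappa)=\int\tfrac12|\nabla\zeta|^2-\Delta\omega_\kappa\cdot\zeta=\tfrac12\mathcal B(\zeta)+O\big(|k|\|\zeta\|_{H^1}^2+\|\zeta\|_{H^1}^3\big).$$

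Now (2.3) yields (a), and then (b).

For (c), expand (2.2) about $\omega_\kappa$. The terms that are at least quadratic in $\zeta$ obey the stated bound. After an integration by parts, the linear term is the integral of $\zeta$ against a bounded function, so we may replace $\zeta$ by $\zeta^\top$. By the symmetry of the Jacobi operator this term becomes $\int\zeta^\top\cdot\dot\tau$, where $\dot\tau$ is the variation of $\tau(\omega_\kappa)$ in the direction $Y$. In the first case $\dot\tau=-P_{\omega_\kappa}\dot k+O(|k|)$ with $\dot k\in\mathcal J$, and $\int\zeta^\top\cdot\dot k=-\int\zeta^\perp\cdot\dot k$. In the second case $\dot\tau=O(|k|)$ by conformal invariance. ∎

For $Y\in C^2(S^2,\mathbb R^K)$ we define the *dipole* $\mathbf p(Y)\in(\mathbb R^K)^2$ by

$$Y(z)=Y(\infty)+\mathbf p(Y)\cdot z/|z|^2+O(|z|^{-2}).$$

On each family we write $\mathbf p(\kappa)=\mathbf p(\omega_\kappa)$ and $\mathrm{ev}(\kappa)=\omega_\kappa(\infty)$. We denote by $d'$ the restriction of the differential to $\ker d\,\mathrm{ev}$.

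**Lemma 2.2.** *There are a nonempty open set $O\subset N$ and $\theta\in(0,\frac1{10}]$ such that, for each family, $O$ consists of regular values of $\mathrm{ev}|_V$ and the following hold at all interior points of $V$ with $\mathrm{ev}(\kappa)\in O$.*

*(a) If $f<\theta$, then $f^{1-\theta}\le|d'f|$.*

*(b) If $0<|\mathbf p|<\theta$, then for all $\nu\in(\mathbb R^K)^2$ with $|\nu|\le1$,*

$$|\nu\cdot\mathbf p|\le|\mathbf p|^\theta\big(|\nu||\mathbf p|+|d'f+\nu\cdot d'\mathbf p|\big)+f/|\mathbf p|.$$

*Proof.* By Sard's theorem the common regular values form a nonempty open set $O_0$. We first fix $q\in O_0$ and find a $\theta$ that works on the compact fibres $V\cap\mathrm{ev}^{-1}(q)$. We use the standard facts on subanalytic sets from [1].

Part (a) is the Łojasiewicz inequality on the fibre. For (b), let $\gamma(t)\in[0,1]$ be the supremum, over $0<|\mathbf p|\le t$ and $0<|\nu|\le1$, of

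$$\frac{\big(|\nu\cdot\mathbf p|-f/|\mathbf p|\big)_+}{|\nu||\mathbf p|+|d'f+\nu\cdot d'\mathbf p|},$$

with $\gamma(t)=0$ if there are no such points. Suppose that $\gamma(t)\not\to0$ as $t\downarrow0$. The curve selection lemma gives an analytic arc $(\kappa(t),\nu(t))$ along which $0\ne\mathbf p\to0$ and the quotient is bounded below by a positive number. Along this arc $t\kappa'\to0$, $|tf'|\le Cf$, and $t\mathbf p'=l\mathbf p+o(|\mathbf p|)$ for some integer $l\geq1$. Evaluating $d'f+\nu\cdot d'\mathbf p$ on $t\kappa'$ gives

$$|\nu\cdot\mathbf p|\le Cf+o\big(|\nu||\mathbf p|+|d'f+\nu\cdot d'\mathbf p|\big).$$

Since eventually $C\le1/|\mathbf p|$, this is a contradiction. So $\gamma(t)\to0$. Being subanalytic, $\gamma$ is then bounded by a positive power of $t$ for small $t$.

The set of $q\in O_0$ over which (a) and (b) hold with $\theta=1/j$ is relatively closed, because $\mathrm{ev}$ is a submersion there. These sets cover $O_0$, so by Baire's theorem one of them has an interior point. ∎

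The last lemma supplies the cycle for the degree argument.

**Lemma 2.3.** *Suppose that the minimising spheres cover $N$. Then there is $q\in O$ such that*

$$\mathcal K=\{\omega\in\mathcal M:\omega(\infty)=q\},\qquad\mathcal K_0=\{\omega\in\mathcal K:\mathbf p(\omega)=0\}$$

*form a pair of compact polyhedra with $\mathcal K\neq\mathcal K_0$. If $m=\dim(\mathcal K\setminus\mathcal K_0)$, then the sum of the $m$-simplices not contained in $\mathcal K_0$ is a mod 2 cycle of $(\mathcal K,\mathcal K_0)$.*

*Proof.* Take a minimising sphere that meets $O$, and let $q\in O$ be the image of an unbranched point. A Möbius reparametrisation of this sphere lies in $\mathcal K\setminus\mathcal K_0$.

In the families of Lemma 2.1, both sets are defined by analytic equations. Projection onto sufficiently many spherical harmonics therefore identifies them with compact real analytic subsets of a Euclidean space. These can be triangulated compatibly [15]. By Sullivan's theorem [31], the link of every point of a real analytic set has even Euler characteristic. Hence each $(m-1)$-simplex not contained in $\mathcal K_0$ is a face of an even number of $m$-simplices. ∎

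## 3 Analysis of maps that carry a bubble

We fix $q\in O$, and $\delta>0$ such that the closed $2\delta$-ball about $q$ in $N$ lies in $O$. Throughout, $s$ is a large number and

$$\varepsilon=e^{-s/2},\qquad r=\varepsilon^{1/10},\qquad\alpha=\theta/2,\qquad G(y)=e^{-|y|^2/4}.$$

We write $a\lesssim b$ if $a\le Cs^Cb$. The symbol $\mathrm{err}$ denotes any quantity that is $O(\varepsilon^{2+\alpha})$. In particular, anything $\lesssim\varepsilon^{2+\theta}$ or $\lesssim\varepsilon^2r$ is $\mathrm{err}$. Discs $D_\rho$ are centred at $0$ unless stated otherwise, and $(\rho,\vartheta)$ are polar coordinates. A subscript $G$ refers to $L^2(\mathbb R^2,G\,dy)$. We recall that $-\Delta+\frac12y\cdot\nabla$ has eigenvalues $0,\frac12,1,\dots$ on this space, and that $\|1\|_G^2=4\pi$ and $\|y_i\|_G^2=8\pi$.

For a smooth map $v:\mathbb R^2\to N$, let $\bar v$ be its $G$-weighted mean over $D_r^c$, and set

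$$Q=\tfrac12\|\nabla v\|_G^2-E_*,\qquad H=\int_{D_r^c}|v-\bar v|^2G+\frac12\int_{\mathbb R^2}\min(|y|,r)^2|\nabla v|^2G,$$

$$W=Q-\tfrac14H,\qquad\Omega=W/H.$$

We call $v$ *admissible* if

1. $H\le s\varepsilon^2$ and $|Q|\le s\varepsilon^2$;
2. $|\nabla v|\le\varepsilon^{4/5}$ on $D_1^c$, and $|v-q|\le\delta$ on $\partial D_2$;
3. the map $\hat v:S^2\to N$ is essential, where $\hat v=v$ on $D_2$ and $\hat v$ is $\pi_N$ of the bounded harmonic extension of $v|_{\partial D_2}$ on $D_2^c$.

Let $h:D_r^c\to\mathbb R^K$ be the bounded harmonic extension of $v|_{\partial D_r}$. We split it as

$$h=h_0+h_1+h_2,\qquad h_1=p\cdot y/|y|^2,$$

where $h_0$ is constant and $h_2$ contains the Fourier modes of order at least two. This defines $p\in(\mathbb R^K)^2$. Finally, put

$$\mathcal T=\tau(v)-\tfrac12y\cdot\nabla v,\qquad X=\begin{cases}-y\cdot\nabla v&\text{on }D_r,\\ v-\bar v&\text{on }D_r^c,\end{cases}\qquad Z=\mathcal T+\tfrac12X.$$

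Here $-\mathcal T$ is the gradient of $Q$. The field $X$ dilates the bubble and multiplies the rest of the map by a constant factor. The goal of this section is the following result. Its first part says that $Q$ is almost homogeneous of degree two with respect to $X$.

**Proposition 3.1.** *Let $v$ be admissible with $\|\mathcal T\|_G\le s\varepsilon$. Then*

$$\langle\mathcal T,X\rangle_G=-2Q-\tfrac\pi4|p|^2+\mathrm{err},\qquad\|X\|_G^2=H-\tfrac\pi2|p|^2+\mathrm{err}.\tag{3.1}$$

*If in addition $H\geq\varepsilon^{2+\alpha/2}$ and $\Omega=\frac1{10s}$, then*

$$\|Z\|_G^2\geq\frac{3W}{2s}.\tag{3.2}$$

### 3.1 Energy estimates

We begin with estimates that need no bound on the tension. Let $\psi=v-h$ on $D_r^c$ and $\psi=0$ on $D_r$. Decompose it orthogonally in $L^2(G)$ as

$$\psi=\psi_0+b\cdot y+\psi_2,$$

with $\psi_0$ constant and $b\in(\mathbb R^K)^2$. Then $\|\psi_2\|_G\le\|\nabla\psi_2\|_G$. Set

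$$\mathfrak e=E(v,D_r)+E(h)-E_*,\qquad I=\frac12\int_{D_r}|y|^2|\nabla v|^2,\qquad J=I+\pi|p|^2\log\tfrac1r.$$

Let $\xi$ and $\lambda$ be the centre and scale of $\hat v$, and put $\Lambda=\lambda+|\xi|$. We will see that Lemma 2.1 applies to $\hat v^\flat$, and we write

$$z=\frac{y-\xi}\lambda,\qquad\omega(y)=\omega_\kappa(z),\qquad\zeta=\hat v-\omega,\qquad\sigma(y)=\frac{\lambda}{\lambda^2+|y-\xi|^2}.$$

Thus $|\nabla\omega|\le C\sigma$, and the area element of the $z$-sphere is $4\sigma^2dy$.

**Lemma 3.2.** *If $v$ is admissible, then $\mathfrak e\geq\mathrm{err}$ and*

$$f(\kappa)^{1/2}+\|\nabla\zeta\|_{L^2}+\|\sigma\zeta\|_{L^2}+\Lambda+|p|+\|\nabla h_2\|_{L^2}+\|\nabla\psi\|_G+|h_0-\bar v|\lesssim\varepsilon,\tag{3.3}$$

$$|p-\lambda\mathbf p(\kappa)|\lesssim\varepsilon r,\tag{3.4}$$

$$c(\Lambda^2+s|p|^2)+\mathrm{err}\le J\le\min\big(CH,\ 0.51\pi s|p|^2+C\Lambda^2\big)+\mathrm{err}.\tag{3.5}$$

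*Up to errors $O(|p|^2+|p|\|\nabla\psi_2\|_G)+\mathrm{err}$, we have*

$$W=\mathfrak e-2\pi\,p\cdot b-\tfrac12J+\tfrac12\|\nabla\psi_2\|_G^2-\tfrac14\|\psi_2\|_G^2,\tag{3.6}$$

$$H=8\pi|b|^2+4\pi\,p\cdot b+J+\|\psi_2\|_G^2.\tag{3.7}$$

*Moreover,*

$$r^2\int_{D_r^c}|\nabla v|^2G=\pi|p|^2+\mathrm{err},\qquad r\int_{\partial D_r}|v-\bar v|^2G=\pi|p|^2+\mathrm{err}.\tag{3.8}$$

*Proof.* The bound on $H$ gives $I\lesssim\varepsilon^2$ and $E(h)\le CE(v,D_{2r}\setminus D_r)\lesssim\varepsilon^2/r^2$. As $E(h_1)=\pi|p|^2/(2r^2)$, we get $|p|\lesssim\varepsilon$.

Each value of $h$ is an average of $v|_{\partial D_r}$ with respect to harmonic measure. By conformal invariance and the Poincaré inequality, $\mathrm{dist}(h,N)\le CE(h)^{1/2}$. The sphere made from $v|_{D_r}$ and $\pi_N\circ h$ differs from $\hat v$ by a sphere of small energy, so it is essential. Hence $\mathfrak e\geq-CE(h)^{3/2}=\mathrm{err}$.

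Since $\psi=0$ on $\partial D_r$, an integration by parts gives the exact formula

$$Q=\mathfrak e-\frac12\int_{D_r}|\nabla v|^2(1-G)-\frac12\int_{D_r^c}|\nabla h|^2(1-G)+\frac12\langle\psi-\psi_0,y\cdot\nabla h\rangle_G+\frac12\|\nabla\psi\|_G^2.\tag{3.9}$$

Here and below, expressions in $h$ are extended by zero to $D_r$. By Fourier expansion,

$$\|h_2\|_{L^2}+\||y|\nabla h_2\|_{L^2}\le Cr\|\nabla h_2\|_{L^2}.$$

So the second and third terms of (3.9) are $\lesssim\varepsilon^2$ in size, and $\|y\cdot\nabla h\|_G\lesssim\varepsilon$. The Gaussian Poincaré inequality now gives $\|\nabla\psi\|_G\lesssim\varepsilon$. As $\psi$ vanishes on $\partial D_r$ and $\log\frac1r\le s$, also $|\psi_0|+|h_0-\bar v|\lesssim\varepsilon$.

It follows that $\int_{D_3}|y|^2|\nabla v|^2\lesssim\varepsilon^2$, and so $E(\hat v)-E_*\lesssim\varepsilon^2$. Lemma 2.1(a) gives the bounds on $f$ and $\zeta$. A fixed amount of the energy of $\hat v$ lies in $\{c\Lambda\le|y|\le C\Lambda\}$. This shows first that $\Lambda\lesssim\varepsilon$, and then that $\Lambda^2\le CI$.

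For $|y|\geq2\Lambda$ we have

$$\omega=\omega(\infty)+\lambda\mathbf p(\kappa)\cdot y/|y|^2+O(\Lambda^2|y|^{-2}),\tag{3.10}$$

with the corresponding bound on the gradient. The trace of $\zeta$ on $\partial D_r$ is $\lesssim\varepsilon$ in $\dot H^{1/2}$. This gives (3.4) and $\|\nabla h_2\|_{L^2}\lesssim\varepsilon$, which completes (3.3). It also gives (3.8).

As $\||y|\nabla\zeta\|_{L^2(D_r)}\lesssim\varepsilon r$, integration of (3.10) yields

$$I=\pi|\lambda\mathbf p(\kappa)|^2\log(r/\Lambda)+O(\Lambda^2)+\mathrm{err}.$$

The annulus $\sqrt\varepsilon<|y|<r$ alone contributes $\frac\pi5s|p|^2+\mathrm{err}$. Since $I\le2H$, we obtain the lower bound in (3.5) and $J\le CH+\mathrm{err}$. If $\Lambda\geq\varepsilon^{1.01}$, then $\log\frac1\Lambda\le0.51s$, while otherwise $\Lambda^2\log\frac1\Lambda\lesssim\varepsilon^{2.02}$. We may decrease $\theta$ in Lemma 2.2, so we assume $\theta\le\frac1{100}$. The latter quantity is then $\mathrm{err}$, and (3.5) follows.

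Finally, up to errors $O(|p|^2+|p|\|\nabla\psi_2\|_G)+\mathrm{err}$, we have

$$\int|\nabla h_1|^2(1-G)=\tfrac\pi2|p|^2\log\tfrac1r,\qquad\|h_1\|_G^2=\pi|p|^2\log\tfrac1r,\qquad\langle h_1,\psi-\psi_0\rangle_G=2\pi\,p\cdot b.$$

The last identity uses $|y|^{-1}\in L^{3/2}(D_1)$ and the Sobolev inequality. The terms involving $h_2$ are $\mathrm{err}$, and $y\cdot\nabla h_1=-h_1$. So (3.9) becomes

$$Q=\mathfrak e-\tfrac14J-\pi\,p\cdot b+2\pi|b|^2+\tfrac12\|\nabla\psi_2\|_G^2,$$

with the same errors. On $D_r^c$ we have $v-\bar v=h_1+b\cdot y+\psi_2$ up to a term $\lesssim\varepsilon r$ in $L^2(G)$. This gives (3.7), and then (3.6). ∎

### 3.2 Maps with small tension

We next show that if the tension is of order $\varepsilon$, then the energy stored inside the bubble is much smaller than $\varepsilon^2$. This is where the choice of $O$ enters.

**Lemma 3.3.** *Let $v$ be admissible with $\|\mathcal T\|_G\le s\varepsilon$. Then $\sup_{D_1}|\zeta|\lesssim\varepsilon$ and*

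$$f(\kappa)+|\mathfrak e|+\|\nabla\zeta\|_{L^2(D_r)}^2+\|\sigma\zeta\|_{L^2}^2\lesssim\varepsilon^{2+\theta}.\tag{3.11}$$

*On the circle $\rho=r$, with derivatives taken from outside,*

$$\|r\partial_\rho\psi\|_{L^2(d\vartheta)}+\|r\nabla h_2\|_{L^2(d\vartheta)}\lesssim\varepsilon^{1+\theta}.\tag{3.12}$$

*Proof.* We have $\|\tau(v)\|_{L^2(D_2)}\lesssim\varepsilon$. We use the standard $H^2$ estimate on regions of small energy [9]. Let $\chi_t$ be a radial cut-off function that equals $1$ on $D_t$ and vanishes outside $D_{2t}$.

*Step 1: the uniform bound.* The map $v$ has small energy on each disc of radius $c(\lambda+|y-\xi|)$ about a point $y\in D_1$. After rescaling this disc to unit size, $\nabla v$ is locally bounded in $L^4$. The inequality

$$|\Delta\zeta|\le|\tau(v)|+|\tau(\omega)|+C(|\nabla v|+\sigma)|\nabla\zeta|+C\sigma^2|\zeta|$$

then shows that $\Delta\zeta\lesssim\varepsilon$ locally in $L^{4/3}$. So the oscillation of $\zeta$ is $\lesssim\varepsilon$ on $D_\lambda(\xi)$ and on each dyadic annulus about $\xi$. By (3.3), $|\zeta|\lesssim\varepsilon$ on $D_\lambda(\xi)$.

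Only $O(s)$ of the annuli have radius $t$ outside $[\lambda\varepsilon^{-2},\varepsilon^2]$. On each of the others, the energy of $v$ is at most $C(t+\lambda/t)$. For the angular energy this is the usual neck estimate, see [14] or [20, Lemma 2.3]. The radial energy differs from it by $O(t)$, by the Pohozaev identity. The oscillations of $v$ and $\omega$ on such an annulus are therefore at most $C(t+\lambda/t)^{1/2}$, and these sum to $O(\varepsilon)$. Hence $\sup_{D_1}|\zeta|\lesssim\varepsilon$. In particular $\omega(\infty)$ lies in the $2\delta$-ball about $q$.

*Step 2: the reduced energy.* Let $Y=\partial_\kappa\omega_\kappa[\dot\kappa]$ with $|\dot\kappa|=1$ and $Y(\infty)=0$. Then $|Y|\le C(1+|z|)^{-1}$, so $\|Y\|_{L^2(D_1)}\lesssim\varepsilon$. Split $Y=\chi_{1/2}Y+(1-\chi_{1/2})Y$. Using the tension bound for the first part and (2.2) for the second, we get $|(\tau(\hat v),Y)|\lesssim\varepsilon^2$. Lemma 2.1(c) gives $|d'f|\lesssim\varepsilon^2$. By Lemma 2.2(a),

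$$f\lesssim\varepsilon^{2+2\theta},\qquad|df|\lesssim\varepsilon^{1+\theta}.$$

*Step 3: decay on the neck.* On the dyadic annulus of radius $t\in[r^2,1]$, the $H^2$ estimate gives $\||\nabla v|^2\|_{L^2}\lesssim\varepsilon^2t^{-3}\le\varepsilon$. So $\|\Delta\zeta\|_{L^2(D_1\setminus D_{r^2})}\lesssim\varepsilon$.

On $D_1\setminus D_{r^2}$ write $\zeta=\zeta_1+\zeta_2$, where $\|\zeta_1\|_{H^2(D_1)}\lesssim\varepsilon$ and $\zeta_2$ is harmonic. We apply the inequality $\int|F(t,\vartheta)|^2d\vartheta\le C\log(2/t)\|F\|_{H^1(D_1)}^2$ to $F=\nabla\zeta_1$, and expand $\zeta_2$ in a Fourier series. This gives a vector $\mathbf m\in\mathbb R^K$ with

$$\|\rho\nabla(\zeta-\mathbf m\log\rho)\|_{L^2(d\vartheta)}\lesssim\varepsilon r\qquad\text{for }r\le\rho\le2r.$$

By (3.10), it follows that $|\int\nabla v\cdot\nabla\chi_r+2\pi\mathbf m|\lesssim\varepsilon r$.

The component of $\nabla v$ normal to $T_{\omega(\infty)}N$ is $O(|v-\omega(\infty)||\nabla v|)$, so the normal component of $\mathbf m$ is $\lesssim\varepsilon r$. Given a unit vector $e\in T_{\omega(\infty)}N$, we can choose a bounded $\dot\kappa$ with $Y(\infty)=e$, because $\mathrm{ev}$ is a submersion. By Lemma 2.1(c) and Step 2, $|(\tau(\hat v),Y)|\lesssim\varepsilon^{1+\theta}$. On the other hand, $|(\tau(\hat v),\chi_rY)|\lesssim\varepsilon r$, and (2.2) gives

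$$\Big|(\tau(\hat v),(1-\chi_r)Y)-e\cdot\int\nabla v\cdot\nabla\chi_r\Big|\lesssim\varepsilon^2/r^2.$$

Thus $|\mathbf m|\lesssim\varepsilon^{1+\theta}$, and $\|r\nabla\zeta\|_{L^2(d\vartheta)}\lesssim\varepsilon^{1+\theta}$ at $\rho=r$.

For a bounded harmonic function on $D_r^c$, the normal and tangential derivatives on $\partial D_r$ have the same $L^2$ norm. Together with (3.10), this gives (3.12) and $\|\nabla(h-\omega)\|_{L^2(D_r^c)}\lesssim\varepsilon^{1+\theta}$.

*Step 4: the improved estimate.* Let $\phi=\zeta$ on $D_r$ and $\phi=h-\omega$ on $D_r^c$, so that $|\phi|\lesssim\varepsilon$. We have

$$\int_{D_r}|\nabla\zeta|^2=\int_{\partial D_r}\zeta\cdot\partial_\rho\zeta-\int_{D_r}\zeta\cdot\big(\tau(v)-\tau(\omega)\big)-\int_{D_r}\zeta\cdot\big(A_v(\nabla v,\nabla v)-A_\omega(\nabla\omega,\nabla\omega)\big).$$

The first two terms on the right are $\lesssim\varepsilon^{2+\theta}$ by the previous steps. Applying (2.1) at $v$ and at $\omega$, the last term, with its sign, equals $\int_{D_r}A_\omega(\nabla\omega,\nabla\omega)\cdot A_\omega(\zeta,\zeta)$ up to an error $\lesssim\varepsilon^3$. Hence $\mathcal B(\phi)\lesssim\varepsilon^{2+\theta}$.

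The set $D_r^c$ has spherical area $\lesssim\varepsilon^2/r^2$, so $\|\sigma(\phi-\zeta)\|_{L^2}^2\lesssim\varepsilon^3/r$ by the embedding $H^1\subset L^4$. Lemma 2.1(b) now gives the bounds on $\zeta$ in (3.11), and the same bounds on $\phi$. Finally,

$$\mathfrak e=f(\kappa)+\int\tfrac12|\nabla\phi|^2-\Delta\omega\cdot\phi.\tag{3.13}$$

On $D_r$ the last integrand is $O(\sigma^2(|\zeta|^2+|df||\zeta|))$ by (2.1), and its integral over $D_r^c$ is $\lesssim\varepsilon^3/r^2$. This proves (3.11). ∎

### 3.3 Proof of Proposition 3.1

*Proof of (3.1).* Write $w=v-\bar v$ and $j=r\partial_\rho\psi|_{\rho=r}$. We have $G\mathcal T=\mathrm{div}(G\nabla v)-GA_v(\nabla v,\nabla v)$. The contribution of $A$ to $\langle\mathcal T,X\rangle_G$ vanishes on $D_r$, and it is $\lesssim\varepsilon^{12/5}$ on $D_r^c$. Integrating by parts, with boundary integrals over $\rho=r$, we obtain

$$\int_{D_r^c}\mathcal T\cdot X\,G=-\int_{D_r^c}|\nabla v|^2G-G(r)\int w\cdot rv_\rho\,d\vartheta+\mathrm{err},$$

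$$\int_{D_r}\mathcal T\cdot X\,G=\tfrac12I-\tfrac12G(r)\int\big(|rv_\rho|^2-|v_\vartheta|^2\big)d\vartheta+\mathrm{err}.$$

Also $\int_{D_r}|\nabla v|^2G=2E(v,D_r)-\frac12I+\mathrm{err}$. On the circle we have $rv_\rho=rh_\rho+j$, and

$$\int w\cdot rh_\rho\,d\vartheta=-2E(h),\qquad\int|rh_\rho|^2d\vartheta=\int|v_\vartheta|^2d\vartheta.$$

Therefore

$$\langle\mathcal T,X\rangle_G+2Q=2\mathfrak e-2(1-G(r))E(h)-G(r)\int\Big((w+rh_\rho)\cdot j+\tfrac12|j|^2\Big)d\vartheta+\mathrm{err}.$$

The dipole $h_1$ cancels in $w+rh_\rho$, so this function is $\lesssim\varepsilon$ in $L^2(d\vartheta)$. By Lemma 3.3 the right-hand side is $-\frac\pi4|p|^2+\mathrm{err}$.

For $\rho\le r$, the Pohozaev identity gives

$$\Big|\int\big(|\rho v_\rho|^2-|v_\vartheta|^2\big)d\vartheta\Big|=2\Big|\int_{D_\rho}\tau(v)\cdot(y\cdot\nabla v)\Big|\lesssim\varepsilon^2.$$

Hence $\int_{D_r}|X|^2G=I+\mathrm{err}$, and the second identity in (3.1) follows from (3.8). ∎

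*Proof of (3.2).* Suppose that $\|Z\|_G^2<3W/(2s)$. By our assumptions, $\mathrm{err}=o(W/s^l)$ for every $l$. We show that the bubble must then be almost branched at $\infty$, and that this contradicts Lemma 2.2(b).

*Step 1: the dipole is small.* The function $y_i$ lies in the kernel of $\Delta-\frac12y\cdot\nabla+\frac12$. Green's formula on $D_r^c$ and (3.12) give

$$\langle Z,y_i\rangle_G=G(r)\int(w-rw_\rho)\,y_i\,d\vartheta+O(\varepsilon^{1+\alpha})=2\pi p_i+O(\varepsilon^{1+\alpha}).\tag{3.14}$$

Here $D_r$ contributes $\lesssim\varepsilon r^2$ and the term involving $A$ contributes $\lesssim\varepsilon^{8/5}$. By Bessel's inequality,

$$\pi s|p|^2\le(3+o(1))W.\tag{3.15}$$

By (3.1), $\langle Z,X\rangle_G=-2W-\frac\pi2|p|^2+\mathrm{err}$. Also $\|X-b\cdot y\|_G^2\le C(J+\|\psi_2\|_G^2)+\mathrm{err}$. So (3.14) gives

$$-2\pi\,p\cdot b=2W+o\big(W+J+\|\nabla\psi_2\|_G^2\big).$$

Inserting this in (3.6), we find

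$$W+\tfrac14\|\nabla\psi_2\|_G^2\le(\tfrac12+o(1))J.$$

By (3.5) and (3.15), $J\le1.54W+C\Lambda^2$. Combining these two inequalities, and using (3.7) with $H=10sW$, we obtain

$$W+J+\|\nabla\psi_2\|_G^2\le C\Lambda^2,\qquad|p|+\|Z\|_G\le C\Lambda/\sqrt s,\qquad|b|\le C\Lambda\sqrt s.\tag{3.16}$$

*Step 2: the bubble is centred.* On $D_r$ we have $\tau(v)=Z+y\cdot\nabla v$. By the divergence identity for the stress-energy tensor,

$$\Big|\int_{D_r}\tau(v)\cdot(\xi\cdot\nabla v)\Big|\le C|\xi|\int_{\partial D_r}|\nabla v|^2=\mathrm{err}.$$

We may replace $\nabla v$ by $\nabla\omega$ at the cost of $\mathrm{err}$. Now $\int_{D_r}|\xi\cdot\nabla\omega|^2\geq c|\xi|^2$, since $\omega_\kappa$ is close to a nonconstant conformal map, and $\int|y-\xi|\sigma^2\le C\lambda$. Hence $|\xi|^2\le C|\xi|(\lambda+\|Z\|_G)+\mathrm{err}$. With (3.16) and (3.4), this gives

$$\Lambda\le C\lambda,\qquad|\mathbf p(\kappa)|\le C/\sqrt s.$$

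*Step 3: the force on the bubble.* On $D_r^c$ we have $\tau(v)=Z+\frac12(y\cdot\nabla v-X)$, and the term $b\cdot y$ cancels in the bracket. So (3.16) yields

$$\|\tau(v)\|_{L^2(D_1)}\le C\lambda,\qquad\|\nabla\hat v\|_{L^2(D_{1/2}^c)}\le C\lambda\sqrt s.$$

Let $d_i=z_i/\max(1,|z|^2)$, and define $\nu_i=(\tau(\hat v),d_i)\in\mathbb R^K$. Splitting with $\chi_{1/2}$ as before gives $|\nu|\le C\lambda^2\sqrt s$.

Any $Y$ that is bounded in $C^2(S^2)$ and vanishes at $\infty$ can be written as $Y=\sum_i\mathbf p_i(Y)d_i+R_Y$. The remainder satisfies $|R_Y|\le C(1+|z|)^{-2}$ and $|\nabla_zR_Y|\le C(1+|z|)^{-3}$. Thus $\|R_Y\|_{L^2(dy)}\le C\lambda$, and

$$(\tau(\hat v),Y)=\nu\cdot\mathbf p(Y)+\int_{D_r}\tau(v)\cdot R_Y+\mathrm{err}.\tag{3.17}$$

For such $Y$ the bound in Lemma 2.1(c) is $\mathrm{err}$, by (3.11) and because $|Y|\lesssim\varepsilon/r$ on $D_r^c$. Taking $Y=\partial_\kappa\omega_\kappa[\dot\kappa]$, we conclude that

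$$|d'f+\nu\cdot d'\mathbf p|\le C\lambda^2.$$

Now take $Y=-y\cdot\nabla\omega$. It is the derivative of $\omega_\kappa$ along the conformal field $-(z+\xi/\lambda)$, which is bounded by Step 2. We have $\mathbf p(Y)=\mathbf p(\kappa)$, and $\tau(v)=Z-Y+y\cdot\nabla\zeta$ on $D_r$. So Lemma 2.1(c) and (3.17) give

$$\nu\cdot\mathbf p(\kappa)=\int_{D_r}Y\cdot R_Y+o(\lambda^2)=\int_{D_r}|R_Y|^2+o(\lambda^2)\geq\int_{D_\lambda(\xi)}|Y|^2+o(\lambda^2)\geq c\lambda^2.$$

The last inequality follows from the compactness of $\mathcal M$. In particular $|\mathbf p(\kappa)|\geq c/\sqrt s$. Since $|\nu||\mathbf p(\kappa)|\le C\lambda^2$, Lemma 2.2(b) now gives

$$c\lambda^2\le Cs^{-\theta/2}\lambda^2+C\sqrt s\,f(\kappa)=o(\lambda^2),$$

which is a contradiction. ∎

## 4 Analysis of the flow

### 4.1 Local estimates

All initial maps below have uniformly bounded energy. On a short time interval that depends only on this bound, $g_0$ and $\eta$, the injectivity radius stays bounded below and every $C^l$ norm of $\partial_tg$ is bounded [21, 8]. We work inside this interval. There a singularity can only be caused by bubbling, and smooth solutions depend continuously on their initial maps. Bochner's formula gives

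$$(\partial_t-\Delta_g)|du|^2\le C(|du|^2+|du|^4),\tag{4.1}$$

and hence the usual parabolic small energy regularity. For a cut-off function $\varphi$, the energy $E_\varphi=\frac12\int\varphi^2|du|^2$ satisfies [25, Lemma 3.2]

$$\Big|\frac{d}{dt}E_\varphi+\int\varphi^2|\tau_g(u)|^2\Big|\le C\|d\varphi\|_{L^\infty}\Big(\int\varphi^2|\tau_g(u)|^2\Big)^{1/2}+C.\tag{4.2}$$

Fix a point of $U$, and isothermal coordinates $x\in D_{4R}$ for $g(t)$ centred there, with conformal factor $1$ at the origin. Here $R$ is small. If $\eta>0$, we obtain these coordinates from normal coordinates by the fixed radial change that is appropriate to constant curvature. The equation becomes

$$\partial_tu=(1+O(|x|))\,\tau(u)+\mathcal V\cdot\nabla u,\qquad|\mathcal V|\le C|x|,\tag{4.3}$$

with coefficients that are uniformly smooth in $x$.

We modify $\bar u$ inside $U$ so that it equals a chosen point $q$ on $D_{4R}$. We will insert a sphere at the origin. By also inserting a sphere of the opposite class elsewhere in $U$, we arrange that the resulting map lies in the prescribed homotopy class.

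### 4.2 Targets that are not covered by minimal spheres

*Proof of Theorem 1.2.* Choose sweepouts based at $q$ with maximal energy at most $E_k+1/j$. If $k=2$, choose them in a fixed based class. Let $T_j\to0$, and insert the maps of the $j$-th sweepout into $\bar u$ on the disc $D_{T_j}$. Suppose that all the resulting solutions are smooth on $[0,T_j]$, for every $j$.

Let $\varphi$ equal $1$ on $D_R$ and vanish outside $D_{2R}$. By (4.2), for $t\le T_j$,

$$E_\varphi(t)+\frac12\int_0^t\!\!\int\varphi^2|\tau_g(u)|^2\le E_\varphi(0)+o(1)\le E_k+o(1).\tag{4.4}$$

By (4.2) and small energy regularity, the solutions converge to $q$ in $C^1$ near $\partial D_R$, uniformly in the parameter and in $t\le T_j$. For boundary parameters this holds on all of $D_R$. After a change that costs energy $o(1)$, the restrictions to $D_R$ therefore form a sweepout at each time. So for some parameter $E(u(T_j),D_R)\geq E_k-o(1)$. For this solution $u_j$, (4.4) gives

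$$E_\varphi(0)\to E_k,\qquad\delta_j:=\int_0^{T_j}\!\!\int\varphi^2|\tau_g(u_j)|^2\to0.$$

Choose $t_j\le T_j$ with $T_j\int\varphi^2|\tau_g(u_j(t_j))|^2\le\delta_j$, and set $v_j(y)=u_j(\sqrt{T_j}\,y,t_j)$. Then $\tau(v_j)\to0$ in $L^2(D_1)$. Integrating $\partial_tu_j$ shows that $v_j\to q$ in $L^2(D_1)$. Applying (4.2) with cut-off functions at scale $\sqrt{T_j}$ shows that $E(v_j,D_1)\to E_k$.

By [9, 18], a subsequence converges to a bubble tree with constant base map $q$, with no loss of energy and with no necks. So $q$ lies on a nonconstant harmonic sphere of energy at most $E_k$. If $k=2$, the restrictions of $u_j(t_j)$ close up to a minimising sequence of essential maps. There is then only one bubble, and it is a minimising sphere. In either case we have a contradiction. ∎

### 4.3 Evolution of the frequency

From now on $N$ is analytic and is covered by minimising spheres. We take $q$, $\mathcal K$ and $\mathcal K_0$ from Lemma 2.3. Let $\mathbb B$ be the closed unit ball in $(T_qN)^2\times\mathbb R^2$, and put

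$$\mathcal P=\mathcal K\times\mathbb B,\qquad\mathcal P_0=(\mathcal K_0\times\mathbb B)\cup(\mathcal K\times\partial\mathbb B).$$

Let $s_0$ be large, and set $\varepsilon_0=e^{-s_0/2}$, $T=\varepsilon_0^2$ and $\lambda_0=\varepsilon_0s_0^{-2}$. For $(\omega^0,a,e)\in\mathcal P$, let $\omega^1(y)=\omega^0((y-\varepsilon_0e)/\lambda_0)$ and define

$$u_0(x)=\pi_N\Big(q+\chi_R(x)\big(\omega^1(x/\varepsilon_0)-q+a\cdot x\big)\Big)\qquad\text{on }D_{4R}.$$

Elsewhere we set $u_0=\bar u$. The modification of $\bar u$ is chosen separately for each of the finitely many components of $\mathcal K$.

Let $\Gamma:\mathbb R^2\to D_{2R}$ be a radial map with bounded derivatives that is the identity on $D_R$ and maps $D_R^c$ into itself. For $s\geq s_0$ we define

$$v(y,s)=u\big(\Gamma(\varepsilon y),T-\varepsilon^2\big),\qquad\varepsilon=e^{-s/2}.$$

In this subsection and the next, $o(1)$ refers to the limit $s_0\to\infty$.

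**Lemma 4.1.** *At $s=s_0$ the map $v$ is admissible, and*

$$p=\lambda_0\mathbf p(\omega^0)+O(\varepsilon r),\qquad b=\varepsilon a+O(\varepsilon r),\qquad|\lambda-\lambda_0|+|\xi-\varepsilon e|=o(\lambda_0),\qquad\|\hat v^\flat-\omega^0\|_{H^1}=o(1).$$

*Moreover $c\varepsilon^2s^{-4}\le H\le C\varepsilon^2$ and $\Omega\le C/\sqrt s$. On $\mathcal P_0$ we have $\Omega<\frac1{10s}$.*

*Proof.* The region $|y|\geq s$ is negligible because of the weight. Elsewhere $v-\omega^1=O(\varepsilon|y|)$, with gradient $O(\varepsilon+\varepsilon|y||\nabla\omega^1|)$. For $r\le|y|\le s$ this gradient is $\varepsilon a+O(\varepsilon^2s/r)$. The claims about $p$, $b$, $\lambda$, $\xi$ and $\hat v^\flat$ follow, as do $\|\nabla\psi_2\|_G\le C\varepsilon r$ and $J\le C\varepsilon^2$.

The function that equals $v-\omega^1$ on $D_r$ and $h-\omega^1$ on $D_r^c$ is $O(\varepsilon r)$ in $L^\infty$ and in $\dot H^1$. So (3.13), with the minimising sphere $\omega^1$ in place of $\omega$, gives $\mathfrak e=\mathrm{err}$. By (3.9) and the definition of $H$, we get $|Q|+H\le C\varepsilon^2$. Hence $v$ is admissible.

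Lemma 3.2 now gives

$$J\geq c(\lambda_0^2+\varepsilon^2|e|^2+s|p|^2),\qquad H\geq c(|b|^2+J),\qquad W\le2\pi|p||b|-\tfrac13J.$$

This proves the bounds on $H$ and $\Omega$. On $\mathcal K_0\times\mathbb B$ we have $W<0$. On $\mathcal K\times\partial\mathbb B$ we have $H\geq c\varepsilon^2$ and $W\le C\varepsilon^2s^{-2}$. ∎

**Lemma 4.2.** *Suppose that the solution is smooth on $[0,T]$, and let $s_*\geq s_0$ be the first time at which $\Omega\le\frac1{10s}$. Then $s_*<\infty$. On $[s_0,s_*]$ the map $v$ is admissible and*

$$H\geq\varepsilon^{2+\alpha/2},\qquad\Omega\le\alpha/100,\qquad|v-q|\le C\varepsilon_0^{4/5}\ \text{ on }\partial D_2.\tag{4.5}$$

*If $\Omega(s_*)=\frac1{10s_*}$, then $\frac{d}{ds}\big(\Omega-\frac1{10s}\big)<0$ at $s_*$.*

*Proof.* By Lemma 4.1 we may assume that $\Omega(s_0)\geq\frac1{10s_0}$. Consider an interval $[s_0,s_1]\subset[s_0,s_*]$ on which

$$\varepsilon^{2+\alpha/2}\le H\le s\varepsilon^2,\qquad\Omega\le\alpha/100.\tag{4.6}$$

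We show that these inequalities are then strict, so that they persist up to $s_*$.

*Admissibility.* We have $0<Q\le H$, and $E(v,D_4\setminus D_{1/4})\le Cs\varepsilon^2/r^2$. Small energy regularity and the bounds on the initial map give $|du|^2\le Cse^{s/10}$ on the circle $|x|=\varepsilon$. A large multiple of $se^{s/10}$ is a supersolution of (4.1), since $\partial_t=e^s\partial_s$. By the maximum principle, a bound of the same form holds on all of $M$ outside this circle. Hence $|\nabla v|\le\varepsilon^{4/5}$ on $D_1^c$. Interior estimates give $|\partial_sv|\le C\varepsilon^{4/5}$ on $\partial D_2$, and so the last part of (4.5). The map $\hat v$ stays essential by continuity.

*The evolution equations.* By (4.3), $\|\partial_sv-\mathcal T\|_G\lesssim\varepsilon(\|\mathcal T\|_G+\varepsilon)$. Here the region $|y|\geq s$ is again negligible, by the interior estimates. Writing $'$ for $d/ds$, we have

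$$Q'=-\langle\mathcal T,\partial_sv\rangle_G,\qquad H'=2\langle X,\partial_sv\rangle_G-\int\min(|y|,r)^2\,\mathcal T\cdot\partial_sv\,G+\mathrm{err}.$$

The two terms that come from differentiating $r$ cancel up to $\mathrm{err}$, by (3.8). Note also that $H\Omega'=Q'-(\frac14+\Omega)H'$.

Suppose first that $\|\mathcal T\|_G>s\varepsilon$. Since $\|X\|_G^2\le2H\le2s\varepsilon^2$, we get $|H'|+H\le\frac14\|\mathcal T\|_G^2$ and $H\Omega'\le-\frac12\|\mathcal T\|_G^2$. Therefore

$$\Omega'\le-s/2,\qquad\big|\big(\log(H/\varepsilon^2)\big)'\big|\le-\Omega'.\tag{4.7}$$

Suppose next that $\|\mathcal T\|_G\le s\varepsilon$. Then (3.1) gives

$$H'+H=-4W-\tfrac\pi2|p|^2+\mathrm{err},\tag{4.8}$$

as well as $\|\mathcal T\|_G^2=\|Z\|_G^2+2W+\frac14H+\frac{3\pi}8|p|^2+\mathrm{err}$. Hence

$$H\Omega'=-\|Z\|_G^2+4\Omega W-\tfrac\pi4(1-2\Omega)|p|^2+\mathrm{err}.\tag{4.9}$$

Again by (3.1), $0\le\|Z+2\Omega X\|_G^2\le\|Z\|_G^2-4\Omega W+\mathrm{err}$. So $\Omega'\le C\varepsilon^{\alpha/2}$.

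*Closing the estimates.* In both cases $\Omega'\le C\varepsilon^{\alpha/2}$, so $0<\Omega\le o(1)$ by Lemma 4.1. The integral of $-\Omega'$ over the times of the first kind is also $o(1)$. At the other times, (4.8) and (3.5) give

$$-o(1)\le\big(\log(H/\varepsilon^2)\big)'\le C\varepsilon^{\alpha/2}.$$

Together with (4.7), this shows that

$$cs_0^{-4}e^{-\alpha(s-s_0)/20}\le H/\varepsilon^2\le C.$$

So (4.6) is strict, as required.

As $u$ is smooth at time $T$, we have $Q\to-E_*$ as $s\to\infty$. Thus $s_*<\infty$. Finally, suppose that $\Omega=\frac1{10s}$ at $s_*$. If $\|\mathcal T\|_G>s\varepsilon$, the last claim follows from (4.7). Otherwise (3.2) and (4.9) give

$$H\Omega'\le\Big(-\frac32+\frac25+o(1)\Big)\frac Ws<-\frac Ws,$$

that is, $\Omega'<-\frac1{10s^2}$. ∎

### 4.4 The degree argument

*Proof of Theorem 1.1.* If the minimising spheres do not cover $N$, then a singularity exists by Theorem 1.2. So suppose that they do. Fix $s_0$ large, and assume for a contradiction that all the solutions parametrised by $\mathcal P$ are smooth on $[0,T]$.

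By Lemma 4.2, the function $\Omega-\frac1{10s}$ is positive before $s_*$ and negative at or immediately after $s_*$. Hence $s_*$ is continuous on $\mathcal P$. By Lemma 4.1 it equals $s_0$ on $\mathcal P_0$. To each point of $\mathcal P\times[0,1]$, with last coordinate $\ell$, we associate the map $v$ at time $s=s_0+\ell(s_*-s_0)$. All of these maps are admissible and satisfy (4.5).

Define a continuous map $\Theta:\mathcal P\times[0,1]\to(T_qN)^2\times\mathbb R^2$ by

$$\Theta=\varepsilon^{-1}\big(P_q(b+\tfrac s4p),\ \xi\big).$$

Let $q'$ be a value of $v$ on $\partial D_2$. Both $p$ and $b$ are linear integral expressions in $v-q'$. By (2.1), their components normal to $T_{q'}N$ are $\lesssim\varepsilon^{8/5}$. Since $q'$ is close to $q$,

$$\Theta=0\quad\text{implies}\quad\xi=0\ \text{ and }\ p=-4b/s+O(\varepsilon^{3/2}).\tag{4.10}$$

*Claim 1: if $\Theta=0$, then $\lambda>\varepsilon^3$.* Otherwise (3.4) and (4.10) give $|p|+|b|\lesssim\varepsilon r$, and so $J=\mathrm{err}$ by (3.5). Then (3.6) and (3.7) give $W\geq\frac14H+\mathrm{err}$, which contradicts (4.5).

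On the open set $\{\lambda>\varepsilon^3\}$, only $O(s)$ dyadic annuli separate the bubble from $\partial D_1$. By (3.3), the mean of $\zeta$ over $\partial D_1$ is then $\lesssim\varepsilon$, so $\omega(\infty)=q+o(1)$. By compactness, $\hat v^\flat$ has $H^1$ distance $o(1)$ from $\mathcal K$. The polyhedron $\mathcal K$ is a neighbourhood retract in $H^1(S^2,\mathbb R^K)$. Applying a fixed retraction to $\hat v^\flat$, we obtain a continuous map

$$S:\{\lambda>\varepsilon^3\}\to\mathcal K.$$

By interpolation, $\|S-\omega_\kappa\|_{C^2}=o(1)$. We use an interior point $\omega_*$, chosen independently of $s_0$, of an $m$-simplex that is not contained in $\mathcal K_0$.

*Claim 2: if $\Theta=0$ and $S=\omega_*$, then $\Omega\geq\frac1{4s}$.* Indeed, $|\mathbf p(\kappa)|\geq c$ and $\xi=0$. So $\Lambda^2\le C|p|^2+\mathrm{err}$ by (3.4), and $J\le0.52\pi s|p|^2+\mathrm{err}$ by (3.5). Inserting (4.10) in (3.6) and (3.7), we find

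$$W\geq\frac{3\pi}{s}|b|^2+\tfrac15\|\nabla\psi_2\|_G^2+\mathrm{err},\qquad H\le9\pi|b|^2+2\|\nabla\psi_2\|_G^2+\mathrm{err}.$$

The claim follows from the lower bound on $H$ in (4.5).

Let $n=\dim N$. Let $\gamma_1:\mathcal K\to S^m$ collapse the complement of the open simplex containing $\omega_*$. Let $\gamma_2:\mathbb R^{2n+2}\to S^{2n+2}$ collapse the complement of a small ball about $0$. By Claim 1 and compactness, if this ball is small enough then

$$\Psi=(\gamma_1\circ S)\wedge(\gamma_2\circ\Theta)$$

extends by the base point to a continuous map from $\mathcal P\times[0,1]$ to $\Sigma:=S^{m+2n+2}$. Put $o=\gamma_1(\omega_*)\wedge\gamma_2(0)$.

On $\mathcal P\times\{1\}$ and on $\mathcal P_0\times[0,1]$ we have $\Omega\le\frac1{10s}$, so $\Psi$ omits $o$ there by Claim 2. Hence $\Psi|_{\ell=0}$ induces the zero map

$$H_{m+2n+2}(\mathcal P,\mathcal P_0;\mathbb Z_2)\to H_{m+2n+2}(\Sigma,\Sigma\setminus\{o\};\mathbb Z_2).$$

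On the other hand, by Lemma 4.1 the map $(S,\Theta)|_{\ell=0}$ is uniformly $o(1)$-close to the identity of $\mathcal K\times\mathbb B$. So $\Psi|_{\ell=0}$ is homotopic to $\gamma_1\wedge\gamma_2$ as a map of these pairs. The latter map sends the product of $[\mathbb B,\partial\mathbb B]$ with the cycle of Lemma 2.3 to the generator. This is a contradiction. Thus some solution becomes singular no later than $T=e^{-s_0}$, which we may take to be less than $T_0$.

It remains to identify the bubble, both here and in the construction of Section 4.2. Choose a small fixed disc about the origin, and then take $s_0$, respectively $j$, large. By (4.2), no energy concentrates outside this disc up to the first singular time. Before that time, the restrictions to the disc close up to essential maps with energy as near to $E_*$ as we like. After normalisation these maps are close to $\mathcal M$ in $H^1$. So exactly one bubble forms, and it is close to $\mathcal M$, smoothly so because it is harmonic. It corresponds to a critical point of one of the functions $f$ near $\{f=0\}$. By the Łojasiewicz inequality $f$ vanishes at this point, so the bubble is a minimising sphere. ∎

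## References

[1] E. Bierstone and P. Milman, Semianalytic and subanalytic sets. Publ. Math. IHÉS 67 (1988).

[2] J. B. van den Berg, J. Hulshof and J. R. King, Formal asymptotics of bubbling in the harmonic map heat flow. SIAM J. Appl. Math. 63 (2003).

[3] J. B. van den Berg and J. F. Williams, (In-)stability of singular equivariant solutions to the Landau–Lifshitz–Gilbert equation. European J. Appl. Math. 24 (2013).

[4] K.-C. Chang, W. Y. Ding and R. Ye, Finite-time blow-up of the heat flow of harmonic maps from surfaces. J. Differential Geom. 36 (1992).

[5] J. Chen and Y. Li, Homotopy classes of harmonic maps of the stratified 2-spheres and applications to geometric flows. Adv. Math. 263 (2014).

[6] M. J. Colbrook, Harmonic spheres and singularities of critical wave maps. arXiv:2612.25611.

[7] J. Dávila, M. del Pino and J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$. Invent. Math. 219 (2020).

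[8] W. Ding, J. Li and Q. Liu, Evolution of minimal torus in Riemannian manifolds. Invent. Math. 165 (2006).

[9] W. Ding and G. Tian, Energy identity for a class of approximate harmonic maps from surfaces. Comm. Anal. Geom. 3 (1995).

[10] A. Douady and C. J. Earle, Conformally natural extension of homeomorphisms of the circle. Acta Math. 157 (1986).

[11] F. Duzaar and E. Kuwert, Minimization of conformally invariant energies in homotopy classes. Calc. Var. 6 (1998).

[12] J. Eells and J. H. Sampson, Harmonic mappings of Riemannian manifolds. Amer. J. Math. 86 (1964).

[13] A. Figalli, X. Ros-Oton and J. Serra, The singular set in the Stefan problem. J. Amer. Math. Soc. 37 (2024).

[14] T. Huxol, M. Rupflin and P. M. Topping, Refined asymptotics of the Teichmüller harmonic map flow into general targets. Calc. Var. 55 (2016).

[15] S. Łojasiewicz, Triangulation of semi-analytic sets. Ann. Scuola Norm. Sup. Pisa 18 (1964).

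[16] F. Merle and H. Zaag, Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$. Duke Math. J. 86 (1997).

[17] C.-C. Poon, Unique continuation for parabolic equations. Comm. Partial Differential Equations 21 (1996).

[18] J. Qing and G. Tian, Bubbling of the heat flows for harmonic maps from surfaces. Comm. Pure Appl. Math. 50 (1997).

[19] P. Raphaël and R. Schweyer, Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow. Comm. Pure Appl. Math. 66 (2013).

[20] C. Robertson and M. Rupflin, Finite-time degeneration for variants of Teichmüller harmonic map flow. arXiv:1807.06363.

[21] M. Rupflin, Flowing maps to minimal surfaces: existence and uniqueness of solutions. Ann. Inst. H. Poincaré Anal. Non Linéaire 31 (2014).

[22] M. Rupflin, Łojasiewicz inequalities for almost harmonic maps near simple bubble trees. arXiv:2101.05527.

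[23] M. Rupflin and P. M. Topping, Flowing maps to minimal surfaces. Amer. J. Math. 138 (2016).

[24] M. Rupflin and P. M. Topping, Teichmüller harmonic map flow into nonpositively curved targets. J. Differential Geom. 108 (2018).

[25] M. Rupflin and P. M. Topping, Global weak solutions of the Teichmüller harmonic map flow into general targets. Anal. PDE 12 (2019); arXiv:1709.01881.

[26] M. Rupflin, A. Waldron and S. Woodward, Topping's conjecture for solutions of harmonic map flow with isolated bubbles. arXiv:2610.13746.

[27] J. Sacks and K. Uhlenbeck, The existence of minimal immersions of 2-spheres. Ann. of Math. 113 (1981).

[28] L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. Ann. of Math. 118 (1983).

[29] M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces. Comment. Math. Helv. 60 (1985).

[30] M. Struwe, On the evolution of harmonic maps in higher dimensions. J. Differential Geom. 28 (1988).

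[31] D. Sullivan, Combinatorial invariants of analytic spaces. In: Lecture Notes in Math. 192, Springer (1971).

[32] P. M. Topping, Winding behaviour of finite-time singularities of the harmonic map heat flow. Math. Z. 247 (2004).
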